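\documentclass[12pt]{amsart}
\usepackage[a4paper, total={15cm, 21cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ps}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\End}{\mathrm{End}}
\setlist[enumerate]{label=(\roman*), itemsep=3pt}

\title[Centralizers and measures of maximal entropy]{Sharp bounds for endomorphisms of the projective line sharing an iterate or a measure of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

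\begin{document}

\begin{abstract}
Let $f$ be a non-exceptional endomorphism of the complex projective line, of degree $d\geq2$. We prove that at most $\max(60,4d)$ endomorphisms of any given degree share the measure of maximal entropy of $f$. In particular the semigroup of all such maps is virtually cyclic, which solves a conjecture of F. Pakovich and extends a theorem of A. Beaumont. We also prove that the union of the centralizers of the iterates of $f$ is the centralizer of $f^{N}$ for some $N\leq\max(4,d-1)$. Both bounds are attained in every degree $d\geq15$. As applications, we obtain a sharp bound for the periods of curves under split endomorphisms of $\Ps^{1}\times\Ps^{1}$, and a Tits alternative for semigroups that need not be finitely generated or cancellative.
\end{abstract}

\maketitle

\section{Introduction}

We write $\End(\Ps^{1})^{+}$ for the semigroup of non-constant complex rational maps, and $fg$ for $f\circ g$. A map is \textit{linear} if it has degree $1$. A non-linear map is \textit{exceptional} if it is conjugate to a power map $z^{\pm d}$, to a Chebyshev polynomial $\pm T_{d}$, or to a Lattès map. A non-linear map $f$, with measure of maximal entropy $\mu_{f}$, gives rise to three semigroups $C(f)\subset C(f^{\infty})\subset E(f)$:
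\[C(f)=\{g\;|\;gf=fg\},\qquad C(f^{\infty})=\bigcup_{n\geq1}C(f^{n}),\]
\[E(f)=\{g\;|\;g^{*}\mu_{f}=\deg(g)\mu_{f}\}.\]
The non-linear elements of $E(f)$ are the maps $g$ with $\mu_{g}=\mu_{f}$. A semigroup containing $f$ is \textit{virtually cyclic} if it has the form
\[\{h_{1},\cdots,h_{r}\}\langle f\rangle:=\{h_{i}f^{j};\;1\leq i\leq r,\;j\geq0\}.\]

Suppose that $f$ is non-exceptional. Pakovich \cite{Pak20} proved that $C(f)$ is virtually cyclic, and conjectured the same for $C(f^{\infty})$ and for $E(f)$ \cite[Conjectures 3.1 and 3.5]{Pak24}. Beaumont \cite[Theorem 1.3, Corollary 1.4]{Bea25} settled the first conjecture, and deduced that $C(f^{\infty})=C(f^{N})$ for some $N$. His proof uses arithmetic equidistribution and gives no bound for $r$ or $N$. The second conjecture was known for polynomials \cite{BE87,SS95}. For rational maps, Levin \cite{Lev90} proved that $E(f)$ has finitely many elements of each degree, and Pakovich \cite{PakSym} bounded, in terms of $\deg(f)$, the number of linear elements of $C(f^{\infty})$.

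The following two examples turn out to be extremal. In both, $\iota$ denotes $z\mapsto1/z$.

\begin{example}\label{ex1}
Let $d\geq2$, $\sigma:z\mapsto e^{i\pi/d}z$, and
\[f:z\mapsto\frac{z^{d}+1}{z^{d}-1}.\]
This map is non-exceptional, because its superattracting cycle $\{1,\infty\}$ is not totally invariant. We have $f\sigma=\iota f$ and $f\iota=\sigma^{d}f$. Let $G$ be the dihedral group of order $4d$ generated by $\sigma$ and $\iota$. If $\omega$ is a smooth $G$-invariant probability measure, then every $d^{-k}(f^{k})^{*}\omega$ is $G$-invariant, and so is the limit $\mu_{f}$. Thus $E(f)$ has at least $4d$ elements in each degree $d^{k}$.
\end{example}

\begin{example}\label{ex2}
Let $d\geq3$, $\eta=e^{i\pi/(d-1)}$, $\sigma:z\mapsto\eta^{2}z$, and
\[f:z\mapsto\eta z\,\frac{2z^{d-1}-1}{2-z^{d-1}}.\]
The fixed point $0$ has multiplier $-\eta/2$, so $f$ is non-exceptional. We have $f\sigma=\sigma f$ and $f\iota=\sigma\iota f$, hence $f^{j}\iota=\sigma^{j}\iota f^{j}$. So $C(f^{\infty})$ contains a dihedral group of order $2d-2$, and $\iota$ commutes with $f^{j}$ only when $d-1$ divides $j$.
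\end{example}

Our main result proves Pakovich's conjecture on $E(f)$, with a sharp uniform bound.

\begin{theorem}\label{theoE}
Let $f$ be a non-exceptional endomorphism of degree $d\geq2$.
\begin{enumerate}
\item $E(f)$ has at most $\max(60,4d)$ elements of any given degree.
\item $E(f)=\{h_{1},\cdots,h_{r}\}\langle f\rangle$ with $r\leq m_{d}\max(60,4d)$, where $m_{d}\leq\log_{2}d$ is the largest $m$ such that $d$ is an $m$-th power. The degrees of the $h_{i}$ are bounded by a computable function of $d$.
\end{enumerate}
\end{theorem}

By Example \ref{ex1}, the bound in $(i)$ is attained for every $d\geq15$. So is the bound for $r$, if moreover $d$ is not a perfect power. We do not claim that these bounds are optimal in the remaining cases, and our bound for the degrees of the $h_{i}$ is very large.

For $C(f^{\infty})$ we obtain a description similar to the one known for polynomials, and the optimal value of $N$ in every degree.

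\begin{theorem}\label{theoC}
Let $f$ be a non-exceptional endomorphism of degree $d\geq2$.
\begin{enumerate}
\item There are maps $\hat{f},\pi,u$ and an integer $j\geq1$ with
\[uf=\hat{f}u,\qquad\pi\hat{f}=f\pi,\qquad\pi u=f^{j},\qquad u\pi=\hat{f}^{j},\]
such that $C(f^{\infty})$ embeds in $C(\hat{f}^{\infty})$, and $C(\hat{f}^{\infty})=K\langle t\rangle$ for a finite group $K$ of linear maps and a map $t$ satisfying $tK=Kt$.
\item $C(f^{\infty})=C(f^{N})$, where $N\leq d-1$ if $d\neq3$, and $N\leq4$ if $d=3$. This is optimal for every $d$.
\item $C(f^{\infty})=\{h_{1},\cdots,h_{r}\}\langle f\rangle$ with $r\leq\max(120,2d-2)$. This is optimal for every $d\geq61$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corN}
If $f$ has degree $d\geq2$ and is not conjugate to a power map, then $C(f^{\infty})=C(f^{N})$ for some $N\leq\max(4,d-1)$.
\end{corollary}

The proof of Theorem \ref{theoE} has two steps, both algebraic. First, we use Lüroth's theorem to build the model $\hat{f}$, in which maps of equal degree in $C(\hat f^{\infty})$ differ by a linear map. This is a simultaneous version of Ritt's construction for one commuting pair (\cite{Rit23}, \cite[\S4]{Bea25}; see also \cite{Pak21}). It gives Theorem \ref{theoC}, independently of Beaumont's theorem. Together with a theorem of Levin and Przytycki, it also shows that elements $g_{1},\cdots,g_{r}\in E(f)$ of equal degree satisfy an equation $\theta g_{1}=\cdots=\theta g_{r}$. Second, we prove that if $r\geq48$ and $\theta$ is chosen minimal, then $\theta$ is a Galois covering or a Chebyshev polynomial (Theorem \ref{theoQ}). The tool here is an inequality of Olson on product sets, applied in the monodromy group of $\theta$.\\

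Our first application concerns curves in $\Ps^{1}\times\Ps^{1}$ that are periodic under a split map $(f_{1},f_{2})$. We only consider irreducible curves whose two projections are dominant; their existence forces $\deg(f_{1})=\deg(f_{2})$. For non-exceptional polynomials, Ghioca and Nguyen \cite{GN17} bounded the periods in terms of the degree, and Pakovich improved their bound (see \cite[\S1]{Pak26}). For non-exceptional rational maps, Pakovich \cite{Pak26} recently deduced from Beaumont's theorem that the periods are bounded for each fixed pair. He notes that no bound depending only on the degree is known. Combining his reduction with our model, we obtain the following.

\begin{theorem}\label{theoP}
Let $f_{1},f_{2}$ be non-exceptional endomorphisms of degree $d\geq2$. There is an integer $N\leq\max(15,2d-2)$ such that the period of every $(f_{1},f_{2})$-periodic curve divides $N$. If $f_{1}=f_{2}$, one can take $N\leq\max(4,d-1)$. Both bounds are attained for every $d\geq9$.
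\end{theorem}

The second application is a Tits alternative. The alternative of \cite{BHPT24} is for finitely generated semigroups, and that of \cite[Corollary 1.7]{Bea25} is for cancellative ones. In the presence of a non-exceptional map, neither assumption is needed.

\begin{corollary}\label{corT}
Let $S$ be a semigroup in $\End(\Ps^{1})^{+}$ containing a non-exceptional map $f$ of degree $d\geq2$. Then one of the following holds:
\begin{enumerate}
\item $S$ contains a free subsemigroup of rank $2$.
\item $S$ has at most $\max(60,4d)$ elements of each degree, and $S=\{h_{1},\cdots,h_{r}\}\langle f\rangle$ with $r\leq m_{d}\max(60,4d)$.
\end{enumerate}
\end{corollary}

\section{Preliminaries}

In this section and the next, $f$ is a non-exceptional endomorphism of degree $d\geq2$. We will often use right cancellation in $\End(\Ps^{1})^{+}$ without comment.

\subsection{Measure of maximal entropy}\label{ss21}
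Pullback by $f$ is injective on measures, since $f_{*}f^{*}$ is multiplication by $d$. Hence $gf\in E(f)$ implies $g\in E(f)$.

\begin{theorem}[{\cite{LP97}, \cite{Ye15}; see \cite[Theorem 3.3]{Pak24}}]\label{theoLP}
If $g\in E(f)$ is non-linear, there are iterates $F$ of $f$ and $G$ of $g$ such that $FG=F^{2}$ and $GF=G^{2}$.
\end{theorem}

The quoted statement assumes that $g$ is also non-exceptional. This is automatic: by \cite{Zdu90}, a map is exceptional exactly when its measure of maximal entropy has the same Hausdorff dimension as its support.

\begin{lemma}\label{lemLP}
If $g\in E(f)$, then $f^{k}g\in C(f^{\infty})$ for all large $k$.
\end{lemma}

\begin{proof}
It is enough to find one such $k$. Suppose that $g$ is non-linear, and take $F,G$ as above. We have $GgF=gGF=gG^{2}=GgG$. Composing with $F$ on the left gives
\[F^{2}gF=F^{2}gG=F^{2}Gg=F^{3}g,\]
so $F^{2}g$ commutes with $F$. If $g$ is linear, apply this to $gf$ and cancel $f$ on the right.
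\end{proof}

\subsection{Centralizers}\label{ss22}
We rely on the following result of Pakovich.

\begin{theorem}[{\cite[Theorem 1.2]{Pak20}}]\label{theoPak}
If $F$ is non-linear and non-exceptional, then $C(F)=\{h_{1},\cdots,h_{r}\}\langle F\rangle$, where $r$ and the degrees of the $h_{i}$ are bounded by computable functions of $\deg(F)$.
\end{theorem}

Fix $n\geq1$, and put $F=f^{n}$ and $S=C(F)$. If $g\in S$, two distinct powers of $g$ lie in the same set $h_{i}\langle F\rangle$. After cancellation we find $g^{a}=F^{b}$ for some $a\geq1$, $b\geq0$, which is Ritt's theorem. As $F$ is central in $S$, the formal fractions $gF^{-j}$, with $g\in S$ and $j\geq0$, therefore form a group $\G$ containing $S$. It is the \textit{group of fractions} of $S$. The subgroup $F^{\Z}$ is central and has finite index.

The degree extends to a homomorphism $\G\rightarrow\Q_{>0}$. Its kernel $K$ is finite and its image is infinite cyclic. Let $e>1$ generate the image, and choose $t\in\G$ of degree $e$. Then $d=e^{m}$ for some $m\geq1$, so $e$ is an integer and $m\leq m_{d}$. We set
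\[\G^{+}=\{\gamma\in\G\;|\;\deg(\gamma)\geq1\}=K\langle t\rangle.\]

\subsection{Exceptional maps and symmetries}\label{ss23}
If $uh=h'u$ with $h,h'$ non-linear and $u$ non-constant, then $h$ is exceptional if and only if $h'$ is \cite[Corollary 4.3]{Mil06}. A map is exceptional if and only if its iterates are \cite[Lemma 2.12]{Pak20}.

The finite groups of linear maps are cyclic, dihedral, or isomorphic to $A_{4}$, $S_{4}$ or $A_{5}$. We count the Klein four-group as dihedral. The next lemma is elementary; estimates of the same kind appear in \cite{Pak20,PakSym}.

\begin{lemma}\label{lemS}
Let $h$ be a map of degree $e\geq2$, not conjugate to a power map. Let $G$ be a finite group of linear maps, and $\phi:G\rightarrow G$ a homomorphism such that $h\sigma=\phi(\sigma)h$ for all $\sigma\in G$.
\begin{enumerate}
\item If $G$ is cyclic, then $|G|\leq e$. If $G$ is dihedral, then $|G|\leq4e$.
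\item Suppose that $\phi$ is bijective. If $G$ contains a dihedral group of order $2k$, $k\geq2$, then $e$ is prime to $k$. If $G$ is itself dihedral of order $2k$, then $k\leq e-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let $\sigma:z\mapsto\zeta z$, of order $k$, generate $G$ or its rotation subgroup. If $\phi(\sigma)\in\langle\sigma\rangle$, then the set of zeros and the set of poles of $h$ are $\sigma$-invariant. One of them meets $\C^{\times}$, so $k\leq e$. Otherwise $G$ is dihedral and $\phi(\sigma)$ has order $2$. Then $k$ is even and $h$ is a function of $z^{k/2}$, so $k\leq2e$.

$(ii)$ Let $\sigma$ generate the rotations of the dihedral subgroup, and let $\tau$ be one of its reflections. Then $\tau$ exchanges the fixed points $x,x'$ of $\sigma$, and $\phi(\tau)$ exchanges those of $\phi(\sigma)$. Hence $h(x)$ and $h(x')$ are the two distinct fixed points of $\phi(\sigma)$. Let $l$ be the local degree of $h$ at $x$, which equals the one at $x'$. It is prime to $k$, because $\phi(\sigma)$ has order $k$. The fiber of $h(x)$ consists of $x$ and of free $\langle\sigma\rangle$-orbits, so $e\equiv l\pmod k$. This proves the first claim, and the second for $k=2$. If $G$ is dihedral and $k\geq3$, then $\phi(\sigma)\in\langle\sigma\rangle$, so $h$ permutes $\{x,x'\}$. Since $h$ is not conjugate to a power map, we have $e\neq l$, and thus $e\geq k+1$.
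\end{proof}

\section{A linear model for centralizers}\label{s3}

We keep the notation $S=C(f^{n})$, $\G$, $K$, $t$, $e$, $m$ of Subsection \ref{ss22}. The purpose of this section is to realize $\G^{+}$ by rational maps, and to draw numerical consequences.

\subsection{The model}

\begin{proposition}\label{propL}
There are an iterate $P$ of $f^{n}$, maps $\pi,u$, and an injective degree-preserving homomorphism $\G^{+}\rightarrow\End(\Ps^{1})^{+}$, $\gamma\mapsto\hat{\gamma}$, such that
\[\pi u=P,\qquad u\pi=\hat{P},\qquad\text{and}\qquad ug=\hat{g}u,\quad\pi\hat{g}=g\pi\quad\text{for all }g\in S.\]
If $S=C(f^{\infty})$, the image of this homomorphism is $C(\hat{f}^{\infty})$.
\end{proposition}

\begin{proof}
The set $\G^{+}$ is a finite union of sets $\gamma\langle f^{n}\rangle$. So there is an iterate $P$ of $f^{n}$ such that $\gamma P\in S$ for all $\gamma\in\G^{+}$. By Lüroth's theorem, the rational functions $\gamma P$ generate a field $\C(u)$. This field contains $P$, so $P=\pi u$ for some $\pi$.

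Let $\gamma\in\G^{+}$. For every $\delta\in\G^{+}$, the function $(\delta P)(\gamma P)=(\delta\gamma P)P$ lies in $\C(uP)$. Since $u$ is a rational expression in the functions $\delta P$, there is a unique map $\hat{\gamma}$ such that
\[u(\gamma P)=\hat{\gamma}uP.\]
It has the same degree as $\gamma$. We obtain a homomorphism, because
\[\widehat{\gamma\delta}\,uP^{2}=u(\gamma P)(\delta P)=\hat{\gamma}u(\delta P)P=\hat{\gamma}\hat{\delta}uP^{2}.\]
If $\hat{\gamma}=\hat{\delta}$, composing with $\pi$ gives $P(\gamma P)=P(\delta P)$, so $\gamma=\delta$ in $\G$. For $g\in S$, cancelling $P$ gives $ug=\hat{g}u$. Then $\pi\hat{g}u=Pg=g\pi u$ and $u\pi u=\hat{P}u$, which yields the other two relations.

Suppose that $S=C(f^{\infty})$. The image of $\G^{+}$ commutes with $\hat{P}$. Conversely, let $h$ commute with $\hat{f}^{l}$. Then $\pi hu$ commutes with $f^{l}$, and $\gamma:=P^{-1}(\pi hu)$ belongs to $\G^{+}$. We have $\hat{P}\hat{\gamma}u=u\pi hu=\hat{P}hu$, so $\hat{P}^{l}\hat{\gamma}=\hat{P}^{l}h$. As $\hat{P}^{l}$ commutes with both $\hat{\gamma}$ and $h$, we get $h=\hat{\gamma}$.
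\end{proof}

The map $\hat{f}$ is non-exceptional, and so is $\hat{t}$, which shares an iterate with it. The group $\hat{K}\cong K$ consists of linear maps, and $\hat{t}$ satisfies the hypothesis of Lemma \ref{lemS} for the automorphism $\sigma\mapsto t\sigma t^{-1}$. We are therefore in one of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $K$ is cyclic of order $k\leq e$;
\item $K$ is dihedral of order $2k$, with $3\leq k\leq e-1$;
\item $K$ is the Klein four-group, and $e$ is odd;
\item $K$ is $A_{4}$, $S_{4}$ or $A_{5}$, and $e$ is prime to $2$, $6$ or $30$ respectively.
\end{enumerate}

\subsection{Central powers}

\begin{proposition}\label{propO}
Let $\gamma\in\G$ have degree $d$, and let $N$ be the order of the permutation $\Phi:x\mapsto\gamma xf^{-1}$ of $\G$. Then $\gamma^{N}=f^{N}$ is central in $\G$, and $N\leq\max(15,2d-2)$. If $\gamma=f$, then $N\leq d-1$ for $d\neq3$, and $N\leq4$ for $d=3$.
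\end{proposition}

\begin{proof}
We have $\Phi^{N}=\mathrm{id}$ exactly when $\gamma^{N}=f^{N}$ and this element is central.

For a fixed unit $a$ of $\Z/k$, the permutations $x\mapsto ax+b$ of $\Z/k$ have a common period at most $k$. Indeed, by the Chinese remainder theorem we may assume that $k$ is a power of a prime $p$. If $a\equiv1\pmod p$, they are $p$-elements acting on $k$ points, so $k$ is a period. Otherwise each has a fixed point, and the order of $a$ is a period.

Now $\Phi$ preserves each coset $Kx$, and $\Phi(\sigma x)=(\gamma\sigma\gamma^{-1})\Phi(x)$. In case (a), $\Phi$ acts on all these cosets by affine maps with the same linear part, so $N\leq k\leq e$. In case (b), the rotation subgroup $R$ is normal in $\G$, and $\Phi^{2}$ preserves each coset of $R$. The same argument gives $N\leq2k\leq2e-2$. In case (c), $N$ divides $3$ if $\gamma$ acts on $K$ with order $3$, and $N$ divides $4$ otherwise.

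In case (d), $K$ has trivial center. So the degree is injective on the centralizer of $K$ in $\G$, and this normal subgroup is central. Hence $N$ divides the least common multiple of the orders of the automorphisms of $K$ induced by $f$ and $\gamma$. These automorphisms lie in $S_{4}$ or $S_{5}$, and in the second case they have the same parity. So $N\leq15$, and $N\leq6$ if $\gamma=f$. This proves the first bound.

Suppose that $\gamma=f$. If $m\geq2$, then $d-1\geq e^{2}-1$. This is at least $e$ and at least $2e-2$, and it is at least $8$ in cases (c) and (d). If $m=1$, then $\G$ is generated by $K$ and $f$, so $N$ is the order of the automorphism of $K$ induced by $f$. In case (a) this is at most $\max(1,k-1)\leq d-1$. In case (b) the automorphism preserves both cosets of $R$, so $N\leq k\leq d-1$. If $K$ is the Klein group, $A_{4}$ or $S_{4}$, then $N\leq4$ and $d$ is odd. If $K=A_{5}$, then $N\leq6$ and $d\geq7$.
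\end{proof}

\section{Equations with many rational solutions}

For a finite set $Q\subset\End(\Ps^{1})^{+}$, consider the field
\[L(Q)=\{\rho\in\C(z)\;|\;\rho g=\rho g'\text{ for all }g,g'\in Q\}.\]
The purpose of this section is to describe $L(Q)$ when $Q$ is large.

\subsection{Product sets}
The following inequality is due to Olson \cite{Ols84}. We recall a proof by Hamidoune's method of atoms.

\begin{lemma}\label{lemO}
Let $B$ be a generating set of a finite group $G$, with $1\in B$. If $A\subset G$ is non-empty and $AB\neq G$, then $|AB\setminus A|\geq|B|/2$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the minimum of $|XB'|-|X|$ over the pairs $(X,B')$ with $B'\in\{B,B^{-1}\}$, $X\neq\varnothing$ and $XB'\neq G$. Choose a minimizing pair with $|X|$ as small as possible. After a left translation, $1\in X$. The set $X^{*}=G\setminus XB'$ satisfies $X^{*}B'^{-1}\subset G\setminus X$, so $(X^{*},B'^{-1})$ is also minimizing. Hence $|G|=|X|+\kappa+|X^{*}|\geq2|X|+\kappa$.

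Let $x\in X$ and $Y=x^{-1}X$. Then $X\cap Y\neq\varnothing$, and
\[|(X\cup Y)B'|\leq|XB'|+|YB'|-|(X\cap Y)B'|\leq|X\cup Y|+\kappa<|G|.\]
By the definition of $\kappa$, the first two inequalities are equalities. So $X\cap Y$ is minimizing, and $Y=X$. Thus $X$ is a proper subgroup, and $XB'$ is a union of at least two of its cosets. It follows that $\kappa\geq|XB'|/2\geq|B|/2$.
\end{proof}

\subsection{The Galois closure}
The Riemann--Hurwitz formula and the gap $1/42$ are standard tools for bounding the genus of a Galois closure; see for instance \cite{Pak18}. Lemma \ref{lemO} lets us use them with a threshold that does not depend on any degree.

\begin{theorem}\label{theoQ}
Suppose that $|Q|\geq48$ and $L(Q)=\C(\theta)$ with $\theta$ non-constant. Then $\deg(\theta)\geq|Q|$. Up to composition with linear maps on both sides, $\theta$ is a Chebyshev polynomial, or the quotient map by a cyclic, dihedral or icosahedral group.
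\end{theorem}

\begin{proof}
Write $M=\deg(\theta)$, fix $g_{1}\in Q$, and put $w=\theta g_{1}$. Let $\Omega$ be the set of the $M$ roots of $\theta(y)=w$ in an algebraic closure of $\C(z)$. It contains $Q$, so $M\geq|Q|$. Let $G$ be the Galois group of this equation over $\C(w)$, and $X\rightarrow\Ps^{1}$ the corresponding Galois covering. The group $G$ acts faithfully and transitively on $\Omega$. Let $G_{1}$ be the stabilizer of $g_{1}$, and $H$ the pointwise stabilizer of $Q$. Their fixed fields lie in $\C(z)$, so $X/G_{1}$ and $X/H$ have genus $0$.

For each branch point $p$, choose a generator $\gamma_{p}$ of an inertia group above $p$, and let $\nu_{p}$ be its order. For $\alpha\in G$, let $\ell_{p}(\alpha)$ be the least $n\geq1$ such that $\gamma_{p}^{n}$ fixes $\alpha g_{1}$. Let $\ell'_{p}(\alpha)$ be the least $n\geq1$ such that $\gamma_{p}^{n}$ fixes $\alpha Q$ pointwise. Then $\ell_{p}$ divides $\ell'_{p}$. We write $\Av$ for the average over $\alpha\in G$. The curve $X/G_{1}$ has $M\,\Av(1/\ell_{p})$ points above $p$, and $X/H$ has $[G:H]\,\Av(1/\ell'_{p})$. The Riemann--Hurwitz formula gives
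\begin{equation}\label{eq1}
\sum_{p}\Big(1-\Av\frac{1}{\ell_{p}}\Big)=2-\frac{2}{M},\qquad\sum_{p}\Big(1-\Av\frac{1}{\ell'_{p}}\Big)=2-\frac{2}{[G:H]}.
\end{equation}
Subtracting, we obtain
\begin{equation}\label{eq2}
\sum_{p}\Av\Big(\frac{1}{\ell_{p}}-\frac{1}{\ell'_{p}}\Big)<\frac{2}{M}.
\end{equation}
The quantity being averaged is non-negative, and it is at least $1/(2\ell_{p})$ wherever $\ell'_{p}\neq\ell_{p}$.

\underline{Step 1}. \textit{If $1\leq n\leq6$ and $\gamma_{p}^{n}\neq1$, then $\gamma_{p}^{n}$ does not fix any set $\alpha Q$ pointwise.}

Let $B=\{\beta\in G\;|\;\beta^{-1}g_{1}\in Q\}$. This set contains $G_{1}$ and has $|Q||G|/M$ elements. It generates $G$. Indeed, an element of the fixed field of $B$ has the form $\rho(g_{1})$ with $\rho\in L(Q)=\C(\theta)$, so it lies in $\C(w)$.

Let $U\subset\Omega$ be the non-empty set of points moved by $\gamma_{p}^{n}$, and let $A=\{\alpha\;|\;\alpha g_{1}\in U\}$. If $\alpha\in AB$, then $\alpha Q$ meets $U$. So if the claim fails, then $AB\neq G$. By Lemma \ref{lemO}, the set $AB\setminus A$ then has density at least $|Q|/(2M)$ in $G$. On this set, $\ell_{p}$ divides $n$ and $\ell'_{p}$ does not. The left side of \eqref{eq2} is therefore at least
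\[\frac{|Q|}{2M}\cdot\frac{1}{12}\geq\frac{2}{M},\]
a contradiction.

\underline{Step 2}. \textit{The curve $X$ has genus at most $1$.}

Put $\nu'_{p}=\min(\nu_{p},7)$, and call a cycle of $\gamma_{p}$ on $\Omega$ \textit{short} if its length $n$ is less than $\nu'_{p}$. If $\alpha g_{1}$ lies in such a cycle, then $\ell'_{p}(\alpha)\neq\ell_{p}(\alpha)$ by Step 1. So each short cycle contributes at least $\frac{n}{M}\cdot\frac{1}{2n}=\frac{1}{2M}$ to \eqref{eq2}. There are thus at most three short cycles, for all $p$ together. Each $\gamma_{p}$ has at most $M/\nu'_{p}$ other cycles, and \eqref{eq1} gives
\[\sum_{p}\Big(1-\frac{1}{\nu'_{p}}\Big)\leq2+\frac{1}{M}<2+\frac{1}{42}.\]
By Hurwitz's classical estimate, this sum is at most $2$. If some $\nu'_{p}$ equals $7$, it follows that there are at most two branch points, or that the $\nu'_{p}$ are $(2,2,7)$. In all cases $\sum(1-1/\nu_{p})\leq2$, which proves the claim.

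\underline{Conclusion}. Suppose that $X$ has genus $1$. Then every $\nu_{p}$ is at most $6$. The covering $X\rightarrow X/H$ is ramified, so $H$ contains a conjugate of some $\gamma_{p}^{n}$ with $0<n<\nu_{p}$. This contradicts Step 1.

Hence $X=\Ps^{1}$. As $|G|\geq48$, the group $G$ is cyclic, dihedral or icosahedral. The subgroup $G_{1}$ has index at least $48$ and contains no non-trivial normal subgroup of $G$. So either $G_{1}$ is trivial, or $G$ is dihedral and $G_{1}$ is generated by a reflection. The map $\theta:X/G_{1}\rightarrow X/G$ is Galois in the first case, and a Chebyshev polynomial in the second.
\end{proof}

\begin{proposition}\label{propM}
Let $\theta$ be as in the conclusion of Theorem \ref{theoQ}, and let $f$ be non-exceptional of degree $d\geq2$. If $\theta f=\tilde{f}\theta$ for some map $\tilde{f}$, then $\deg(\theta)\leq\max(60,4d)$.
\end{proposition}

\begin{proof}
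Let $M=\deg(\theta)$. Suppose that $\theta$ is the quotient map by $G$. For $\sigma\in G$ we have $\theta f\sigma=\theta f$, so $f\sigma=\phi(\sigma)f$ for a unique $\phi(\sigma)\in G$, and $\phi$ is a homomorphism. Either $G$ is icosahedral and $M=60$, or $M\leq4d$ by Lemma \ref{lemS} $(i)$.

Otherwise, after a change of coordinates, $\theta=T_{M}$, where $T_{M}J=J(z^{M})$ and $J(z)=z+1/z$. Suppose that $M>2d$. The map $\theta_{1}=T_{M}J$ is the quotient by a dihedral group $D$ of order $2M$. Put $F=fJ$, so that $T_{M}F=\tilde{f}\theta_{1}$ is $D$-invariant. At most $\deg(F)=2d$ elements $\sigma\in D$ satisfy $F\sigma=F$. So the orbit of $F$ has at least three elements, and $F\sigma\neq\pm F$ for some $\sigma\in D$.

The components of the curve $T_{M}(x)=T_{M}(y)$, other than $y=\pm x$, are parametrized birationally by $z\mapsto(J(z),J(\xi z))$, where $\xi^{M}=1$ and $\xi\neq\pm1$. Since $(F,F\sigma)$ maps into one of them, $fJ=JF_{1}$ for some map $F_{1}$. This map is non-exceptional of degree $d$, and $\theta_{1}F_{1}=\tilde{f}\theta_{1}$. Lemma \ref{lemS} $(i)$ gives $2M\leq4d$, a contradiction.
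\end{proof}

\subsection{Left factors of iterates}
The next lemma is only used to bound the degrees of the maps $h_{i}$ in Theorem \ref{theoE}.

\begin{lemma}\label{lemF}
Let $f$ be non-linear, and suppose that $f^{n}=av$ with $\deg(a)\leq A$ and $n>(A!)^{2A}$. Then $v\in\C(f)$.
\end{lemma}

\begin{proof}
Suppose not. For $0\leq j<n$, write $\C(v,f^{n-j})=\C(v_{j})$ and $f^{n-j}=a_{j}v_{j}$. Then $2\leq\deg(a_{j})\leq A$. For $i<j$, the covering $a_{j}$ is a component of the normalized pullback of $a_{i}$ by $f^{j-i}$.

Each $a_{j}$ is a left factor of $f^{n}$. So a critical value of $a_{j}$ has at most $(1-1/A)\deg(f^{n})$ preimages under $f^{n}$. By the Riemann--Hurwitz formula, fewer than $2A$ points have this property. There are at most $(A!)^{2A}$ isomorphism classes of coverings of degree at most $A$ branched only over these points. Hence $a_{i}$ and $a_{j}$ are isomorphic for some $i<j$.

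The pullback of $a_{i}$ by $f^{j-i}$ is then irreducible and isomorphic to $a_{i}$. The same follows for its pullback by $f^{l(j-i)}$, for every $l\geq1$. But $a_{i}$ is a left factor of $f^{l(j-i)}$ for large $l$, and then this pullback has a component of degree $1$. This is a contradiction.
\end{proof}

\section{Proof of Theorems}

\subsection{The semigroup \texorpdfstring{$C(f^{\infty})$}{C(f∞)}}

\begin{proof}[Proof of Theorem \ref{theoC}]
Apply Proposition \ref{propO} to $S=C(f^{n})$ and $\gamma=f$. It shows that each $C(f^{n})$ is contained in $C(f^{N})$ for some $N\leq\max(4,d-1)$. Hence $C(f^{\infty})=C(f^{n})$ for $n=\max(4,d-1)!$. From now on we use this value of $n$, so that $S=C(f^{\infty})$.

Assertion $(i)$ is now Proposition \ref{propL}, and the bound in $(ii)$ is Proposition \ref{propO}. That bound is trivially attained for $d=2$. It is attained by Example \ref{ex2} for $d\geq4$, and by Example \ref{ex3} below for $d=3$.

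Every left coset of $f^{\Z}$ in $\G$ meets $S$. Choosing an element of $S$ of least degree in each coset, we get $S=\{h_{1},\cdots,h_{r}\}\langle f\rangle$ with $r=m|K|$. In cases (a), (b) and (c) of Section \ref{s3}, we have $r\leq m(2e-2)\leq2e^{m}-2$. In case (d), $r\leq120$ if $m\leq2$. If $m\geq3$, then $r\leq2e^{m}-2$, because $e$ is at least $3$, $5$ or $7$ when $|K|$ is $12$, $24$ or $60$. This proves the bound in $(iii)$. In Example \ref{ex2}, the $2d-2$ linear maps must all appear among the $h_{i}$.
\end{proof}

\begin{example}\label{ex3}
Let $s=i\sqrt{3}$ and $p(z)=z^{4}+2sz^{2}+1$. The roots of $p$ are the vertices of a regular tetrahedron, whose group $A_{4}$ commutes with
\[f_{0}(z)=z-4\frac{p(z)}{p'(z)}=-\frac{sz^{2}+1}{z^{3}+sz}.\]
The rotation $\rho:z\mapsto iz$ normalizes this group and acts on it with order $4$. For $f=\rho f_{0}$ and $\sigma\in A_{4}$, we have $f^{j}\sigma=\rho^{j}\sigma\rho^{-j}f^{j}$. So $A_{4}\subset C(f^{j})$ if and only if $4$ divides $j$. The critical points of $f_{0}$ are the four roots of $p(iz)$, and $f_{0}$ maps them onto the roots of $p$. Thus $f$ has four periodic critical points, and it is non-exceptional.
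\end{example}

\begin{proof}[Proof of Corollary \ref{corN}]
By Theorem \ref{theoC}, we may assume that $f$ is exceptional. We use the description of $C(f^{\infty})$ in \cite[Lemma 2.3 and \S5.1]{Bea25}.

\underline{Chebyshev case}. It is shown there that $C(f^{\infty})=C(f^{2})$.

\underline{Lattès case}. Write $\Ps^{1}=E/\langle\omega\rangle$, where $E$ is an elliptic curve and $\omega$ has order $2$, $3$, $4$ or $6$. The group $V=\ker(1-\omega)$ is $(\Z/2)^{2}$, $\Z/3$, $\Z/2$ or trivial. The map $f$ and any $g\in C(f^{\infty})$ lift to affine maps $x\mapsto\alpha x+b$ and $x\mapsto\beta x+c$ of $E$, with $b,c\in V$. Moreover $g$ commutes with $f^{j}$ if and only if the lifts commute. This condition reads
\[(1+\alpha+\cdots+\alpha^{j-1})y=0,\qquad\text{where }y=(\alpha-1)c-(\beta-1)b\in V.\]
It says that $0$ is fixed by the $j$-th iterate of the map $x\mapsto\alpha x+y$ of $V$. Suppose that $\alpha$ acts with order $3$ on $V=(\Z/2)^{2}$, or trivially on $V=\Z/3$. Then all cycle lengths of these maps divide $3$, whatever $y$ is. In the other cases they all divide $4$. So we can take $N=3$ or $N=4$.
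\end{proof}

\subsection{Virtual cyclicity of \texorpdfstring{$E(f)$}{E(f)}}\label{ss52}

\begin{proof}[Proof of Theorem \ref{theoE}]
We use the model of Proposition \ref{propL} for $S=C(f^{\infty})$, and we put $c=\max(60,4d)$.

\underline{Step 1: the bound in each degree}. Let $\theta_{K}$ be the quotient map by $\hat{K}$, and let $\Xi=\theta_{K}u$. If $g,g'\in S$ have the same degree, then $\hat{g}'\in\hat{K}\hat{g}$. Therefore
\begin{equation}\label{eq3}
\Xi g=\theta_{K}\hat{g}u=\theta_{K}\hat{g}'u=\Xi g'.
\end{equation}

Let $Q_{0}\subset E(f)$ be a finite set of at least $48$ maps of equal degree. Define $Q_{j+1}=Q_{j}f\cup fQ_{j}$. Each $Q_{j}$ consists of maps of equal degree, and $|Q_{j}|\geq|Q_{0}|$. By Lemma \ref{lemLP}, there is a $k$ with $f^{k}Q_{0}\subset S$, and then $f^{k}Q_{j}\subset S$ for all $j$. By \eqref{eq3}, every field $L(Q_{j})$ contains the non-constant function $\Xi f^{k}$.

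Since $Q_{j}f\subset Q_{j+1}$, these fields decrease with $j$. So for some $j$ we have $L(Q_{j})=L(Q_{j+1})=\C(\theta)$, with $\theta$ non-constant. Since $fQ_{j}\subset Q_{j+1}$, we have $\theta f\in L(Q_{j})$. In other words, $\theta f=\tilde{f}\theta$ for some $\tilde{f}$. Theorem \ref{theoQ} and Proposition \ref{propM} give
\[|Q_{0}|\leq|Q_{j}|\leq\deg(\theta)\leq c.\]
This proves $(i)$.

\underline{Step 2: the number of generators}. Let $S'$ be any subsemigroup of $E(f)$ containing $f$. Call $h\in S'$ \textit{primitive} if $h\notin S'f$. Every element of $S'$ has the form $hf^{j}$ with $h$ primitive. By right cancellation, the sets $h\langle f\rangle$ are disjoint for distinct primitive $h$.

By Lemma \ref{lemLP}, all degrees in $E(f)$ are powers of $e$, so they fall into at most $m\leq m_{d}$ classes modulo powers of $d$. Finitely many primitive elements in one class can be brought to a common degree by composing on the right with iterates of $f$, and they remain distinct. By $(i)$, each class contains at most $c$ primitive elements. Hence $S'=\{h_{1},\cdots,h_{r}\}\langle f\rangle$ with $r\leq m_{d}c$.

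\underline{Step 3: the degrees of the generators}. Let $g$ be primitive in $E(f)$. The $c+1$ maps $f^{i}gf^{c-i}$, $0\leq i\leq c$, have the same degree, so two of them coincide. After cancellation, $f^{i}g$ commutes with $f^{j-i}$ for some $0\leq i<j\leq c$. By Theorem \ref{theoPak}, $f^{i}g=hf^{l}$ for some $l\geq0$, where $\deg(h)\leq D$ and $D$ is a computable function of $d$.

Write $\C(g,f^{l})=\C(v)$ and $f^{l}=av$. As $g$ is a root of $f^{i}(y)=h(f^{l})$, we have $\deg(a)\leq A:=d^{c}$. If $l>(A!)^{2A}$, Lemma \ref{lemF} gives $g=g'f$ for some map $g'$. Then $g'\in E(f)$ by Subsection \ref{ss21}, contrary to the choice of $g$. So $l\leq(A!)^{2A}$, and $\deg(g)\leq Dd^{l}$ is bounded by a computable function of $d$.
\end{proof}

\subsection{Periodic curves}
We use Pakovich's results on generalized Lattès maps \cite[Proposition 3.3, Theorems 2.7, 4.1 and 4.14, Lemma 4.4]{Pak23}, in the form collected in \cite[\S2]{Pak26}. Their definition will not be needed. Call a non-linear map \textit{reduced} if it is not a generalized Lattès map. Reduced maps are non-exceptional, and their iterates are reduced. Moreover:
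\begin{enumerate}[label=(P\arabic*)]
\item For every non-exceptional $f$, there are a reduced $F$ and a non-constant $\theta$ with $\theta F=f\theta$.
\item If $\theta_{i}F_{i}=f_{i}\theta_{i}$ for $i=1,2$, then every $(f_{1},f_{2})$-periodic curve is the image under $(\theta_{1},\theta_{2})$ of an $(F_{1},F_{2})$-periodic curve.
\item If $f_{1},f_{2}$ are non-exceptional, every $(f_{1},f_{2})$-invariant curve has a rational parametrization $(x_{1},x_{2})$ such that $x_{i}b=f_{i}x_{i}$ for some map $b$.
\item If $F$ is reduced and $xb=Fx$ with $x$ non-constant, then $yF=by$ for some non-constant $y$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{theoP}]
By (P1) and (P2), we may assume that $f_{1}$ and $f_{2}$ are reduced; if they are equal, we use the same lift for both. We may also assume that a periodic curve exists. Let $S=C(f_{1}^{\infty})$, with group of fractions $\G$. Let $I$ be the set of non-constant maps $v$ such that $vf_{1}^{s}=f_{2}^{s}v$ for some $s\geq1$. Then $f_{2}I\subset I$ and $IS\subset I$.

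Apply (P3) to a curve of period $s$, and then (P4) to $f_{1}^{s}$. The curve is parametrized by $(x_{1}y,x_{2}y)$, that is, by a pair $(g,v)\in S\times I$. Exchanging the two factors, we also find a non-constant $w$ with $wf_{2}^{s}=f_{1}^{s}w$. We fix one such $w$, and take $w=\mathrm{id}$ if $f_{1}=f_{2}$. Note that $wI\subset S$.

The map $v\mapsto wv$ is injective on $I$. Indeed, suppose that $wv=wv'$. Since $vw\in C(f_{2}^{\infty})$, some positive power of $vw$ lies in $\langle f_{2}\rangle$. Hence $f_{2}^{k}v=f_{2}^{k}v'$ for all large $k$. For suitable $k$ this reads $vf_{1}^{k}=v'f_{1}^{k}$, and so $v=v'$.

Next, the element $\gamma=(wf_{2}v)(wv)^{-1}$ of $\G$ does not depend on $v\in I$. It is unchanged when $v$ is replaced by $vh$ with $h\in S$. Given $v,v'\in I$, there are $h,h'\in S$ with $wvh=wv'h'$, and then $vh=v'h'$ by injectivity. The element $\gamma$ has degree $d$, and it equals $f_{1}$ if $f_{1}=f_{2}$.

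Let $N$ be given by Proposition \ref{propO}, so that $\gamma^{N}=f_{1}^{N}$ is central. For $v\in I$ we get
\[wf_{2}^{N}v=\gamma^{N}(wv)=wvf_{1}^{N},\]
hence $f_{2}^{N}v=vf_{1}^{N}$. Also $f_{1}^{N}g=gf_{1}^{N}$ for $g\in S$. So every periodic curve is invariant under $(f_{1},f_{2})^{N}$.

For sharpness, take $f,\sigma,\iota$ from Example \ref{ex2}. The graph of $\iota$ has period $d-1$ under $(f,f)$. We have $(\iota f)^{2j}=\sigma^{-j}f^{2j}$ and $(\iota f)^{2j+1}=\iota\sigma^{-j}f^{2j+1}$. So $\iota f$ is non-exceptional, and the diagonal has period $2d-2$ under $(f,\iota f)$.
\end{proof}

\subsection{The Tits alternative}

\begin{proof}[Proof of Corollary \ref{corT}]
Suppose that $S$ contains no free subsemigroup of rank $2$. By \cite[Theorem 1.3]{BHPT24}, every non-linear $g\in S$ has the same preperiodic points as $f$. By \cite[Theorem 1.4]{YZ21}, this implies $\mu_{g}=\mu_{f}$. If $\sigma\in S$ is linear, then $\sigma f\in E(f)$, so $\sigma\in E(f)$. Thus $S\subset E(f)$, and we conclude by Steps 1 and 2 of Subsection \ref{ss52}.
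\end{proof}

\end{document}
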